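\documentclass[11pt]{amsart}
\usepackage{amssymb, amsmath, hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Om}{\Omega}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\step}[1]{\medskip\begin{center}{\it #1}\end{center}\medskip}

\begin{document}
\title{A local rigidity theorem for H\'{e}non maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f,g$ be H\'enon maps. We show that a holomorphic map which is defined near one point of the forward Julia set of $f$, and pulls back the non-escaping set of $g$ to that of $f$, extends to a polynomial automorphism conjugating iterates of $f$ and $g$. Second, a holomorphic automorphism of $\C^2$ taking the compact Julia set of $f$ to that of $g$ is polynomial and conjugates iterates. In particular, any two polynomial automorphisms of positive entropy with the same Julia set share an iterate. Finally, we determine the biholomorphisms between the associated \textit{Short} $\C^2$'s.
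\end{abstract}

\maketitle

\section{Introduction}

\noindent By the work of Baker--Er\"emenko \cite{BE} and Beardon \cite{Be}, a polynomial in one variable is determined by its Julia set up to iteration and symmetry. One may ask whether a small piece of the Julia set is enough. Levin \cite{Lv}, Dujardin--Favre--Gauthier \cite{DFG} and Ji--Xie \cite{JX} have shown that conformal maps between pieces of Julia sets are very rigid, and that under suitable hypotheses they come from algebraic correspondences.

\medskip

This note answers the corresponding question for non-escaping sets in $\C^2$, and then uses the answer to treat compact Julia sets. A {\it H\'enon map} is a finite composition $f$ of maps
\[
(x,y)\mapsto (b_jy,\,p_j(y)-\delta_jx),\qquad \deg p_j\ge 2,\quad b_j\delta_j\neq0.
\]
Every polynomial automorphism of positive entropy is polynomially conjugate to one \cite{FM}. Let $d_f$ be the degree of $f$ and $\delta_f$ its Jacobian. The sets $K_f^\pm$ of points with bounded forward, respectively backward, orbit are the zero sets of the Green's functions
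\[
G_f^\pm=\lim_{n\to\infty}d_f^{-n}\log^+\Vert f^{\pm n}\Vert .
\]
These are continuous, plurisubharmonic, and pluriharmonic on $U_f^\pm=\C^2\sm{}K_f^\pm$. Put
\[
J^\pm_f=\pa K^\pm_f,\quad K_f=K^+_f\cap K^-_f,\quad J_f=J^+_f\cap J^-_f,\quad \mu_f^\pm=dd^cG_f^\pm,\quad \mu_f=\mu_f^+\wedge\mu_f^- .
\]
Then $\mu_f$ is the measure of maximal entropy, and its support $J_f^*$ lies in $J_f$.

\medskip

Bera--Pal--Verma \cite{BPV} proved that a holomorphic automorphism of $\C^2$ preserving both $K_f^+$ and $K_f^-$ is polynomial and closely related to an iterate of $f$. Bera--Verma \cite{BV} recently removed the assumption on $K_f^-$. Lamy \cite{La} had shown that polynomial automorphisms with the same $G^+$ share an iterate, and Cantat--Dujardin \cite{CD1} showed that holomorphic conjugacies between H\'enon maps are polynomial. All these results concern automorphisms of the whole of $\C^2$. Our first theorem needs only a germ, which is not assumed to be injective.

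\begin{thm}\label{local}
Let $f,g$ be H\'enon maps and let $\Om\subset\C^2$ be a connected open set that meets $J_f^+$. Suppose that $F:\Om\to\C^2$ is holomorphic and
\[
F^{-1}(K_g^+)=K_f^+\cap\Om .
\]
Then $F$ is the restriction of a polynomial automorphism of $\C^2$, and $F\circ f^a=g^b\circ F$ for some integers $a,b\ge1$.
\end{thm}

Conversely, an automorphism satisfying such a relation clearly maps $K_f^\pm$ onto $K_g^\pm$. For automorphisms of $\C^2$, the unbounded sets $K^\pm$ can be replaced by compact ones.

\begin{thm}\label{compact}
Let $f,g$ be H\'enon maps and $F$ a holomorphic automorphism of $\C^2$. Suppose that either
\begin{itemize}
\item[(i)] $F(K_f)=K_g$, or $F(J_f)=J_g$, or $F(J^*_f)=J^*_g$; or
\item[(ii)] $F^*\mu_g$ and $\mu_f$ are not mutually singular.
\end{itemize}
Then $F$ is polynomial, and $F\circ f^a=g^b\circ F$ for some integers $a\ge1$ and $b\neq0$.
\end{thm}

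Conjugating two given maps separately to H\'enon maps, we obtain:

\begin{cor}\label{iterate}
Let $f,g$ be polynomial automorphisms of $\C^2$ of positive entropy. If they have the same set $K$, $J$ or $J^*$, or if their measures of maximal entropy are not mutually singular, then $f^a=g^b$ for some non-zero integers $a,b$.
\end{cor}

When $f$ and $g$ are H\'enon maps in the same coordinates, the case of equal sets or measures is known \cite{La, DF}; see also \cite{B}. In general, Dujardin \cite{Du} proved that $\mu_f=\mu_g$ forces a common iterate unless both maps are conservative with connected Julia set. He conjectured that this exception can be removed, and described the problem $J_f=J_g$ as widely open. Corollary \ref{iterate} settles both. We do not know whether Theorem \ref{compact} holds for germs, or whether $K^+$ can be replaced by $J^+$ in Theorem \ref{local}.

\medskip

The proof of Theorem \ref{local} has four steps. Potential theory shows that $F$ preserves the foliation of the escaping set. This foliation does not extend across $J^+$, even along one disc, and a rescaling argument then shows that $F$ has constant Jacobian. Hence $F$ extends along the leaves, which makes the maps $g^m\circ F\circ f^{-n}$ extremely close to polynomial maps of bounded degree. These have only finitely many limits, and $F$ is recovered from one of them. For Theorem \ref{compact}, we magnify the two measures at a typical point and compare their product structures. The exceptional case is excluded by a theorem of Cantat--Dujardin \cite{CD2}, whose relevance was pointed out in \cite{Du}.

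\medskip

The sub-level sets of $G_f^+$ are examples of \textit{Short} $\C^2$'s \cite{Fo}. In the last section we show that every biholomorphism between two of them is polynomial.

\section{B\"ottcher functions and the foliation of the escaping set}

\noindent In this section we drop the subscript $f$. The letter $C$ denotes a constant that may change from line to line. We use the following facts; see \cite{BS1, BS3, BLS, DS}.

\begin{itemize}
\item[(a)] The current $\mu^+$ has support $J^+$ and gives no mass to curves. So if a connected open set $\Om$ meets $J^+$, then $J^+\cap\Om$ lies in no proper analytic subset of $\Om$.
\item[(b)] $K^+$ meets each line $\{x=\text{const}\}$ in a compact set. So a non-negative plurisubharmonic function near $K^+$ that vanishes on $J^+$ vanishes on $K^+$.
\item[(c)] The stable manifold of a saddle periodic point, or of $\mu$-almost any point, is an injectively immersed copy of $\C$ that is dense in $J^+$. No algebraic curve contains all the saddle points.
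\item[(d)] An injectively immersed copy of $\C$ in $\C^2$ contains every connected immersed curve with which it shares an open piece.
\end{itemize}
For (d), note that the copy is open in a component of the Riemann surface of germs of smooth curves. This component is not compact, so it cannot contain $\C$ as a proper open subset.

For $z$ in a given bounded set and $n\ge1$, the usual filtration gives the first of the following estimates, and the chain rule gives the second:
\begin{equation}\label{growth}
\Vert f^n(z)\Vert\le Ce^{d^nG^+(z)},\qquad \Vert Df^n(z)^{\pm1}\Vert\le C^ne^{2d^nG^+(z)}.
\end{equation}
For $z$ in a compact subset of $U^+$, the points $f^n(z)=(x_n,y_n)$ satisfy, uniformly,
\begin{equation}\label{cone}
x_n/y_n\to0,\qquad \log|y_n|=d^nG^+(z)+O(1).
\end{equation}

On $U^+$ consider the closed holomorphic form $\omega=2\pa G^+$ and the holomorphic vector field $\X$ defined by $\omega(e)=\det(\X,e)$. Then $\omega(\X)=0$, and $f^*\omega=d\cdot\omega$ gives
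\begin{equation}\label{equiv}
Df\,\X=(\delta/d)\,\X\circ f .
\end{equation}
On $\{|y|>\max(|x|,R)\}$ with $R$ large we have $\omega=d\phi/\phi$, where $\phi=y(1+O(1/|y|))$ is the B\"ottcher function \cite{HO, BPV}. By the Cauchy estimates, for $|x|\le|y|/2$ and $|y|$ large,
\begin{equation}\label{asym}
\omega=dy/y+O(|y|^{-2}),\qquad \X=y^{-1}\pa_x+O(|y|^{-2}).
\end{equation}
In particular $\omega$ and $\X$ have no zeros on $U^+$. Let $\Phi_t$ be the local flow of $\X$. In the coordinates $(x',y')=(x,y)/Y$, the field $Y^2\X$ tends to $(1/y')\pa_{x'}$ near $(0,1)$ as $Y\to\infty$. So there is $\eta>0$ such that, if $w=(x,y)$ has $|x|\le|y|/10$ and $|y|$ large, then
\begin{equation}\label{flow}
\Phi_t(w)\text{ is defined and }\Vert\Phi_t(w)\Vert\le2\Vert w\Vert\quad\text{for }|t|\le\eta|y|^2.
\end{equation}

The next proposition rests on the super-exponential contraction of $\X$, which goes back to \cite{BS5}.

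\begin{prop}\label{nofield}
Let $\gamma,\xi:\D\to\C^2$ be holomorphic, and suppose that $\gamma(\D)$ meets both $K^+$ and $U^+$. If $\omega_{\gamma(\zeta)}(\xi(\zeta))=0$ whenever $\gamma(\zeta)\in U^+$, then $\xi\equiv0$.
\end{prop}

\begin{proof}
Suppose not. Let $u=G^+\circ\gamma$ and let $\zeta_0\in\D$ be a boundary point of $\{u>0\}$. Dividing by a power of $\zeta-\zeta_0$, we may assume that $\xi(\zeta_0)\ne0$. The functions
\[
h_n=d^{-n}\log\Vert Df^n(\gamma)\,\xi\Vert
\]
are subharmonic. By \eqref{growth}, they are locally uniformly bounded above, $\limsup h_n\le0$ on $\{u=0\}$, and $h_n(\zeta_0)\to0$. Where $u>0$, $\xi$ is a multiple of $\X$, so $\limsup h_n\le-u$ by \eqref{cone}--\eqref{asym}. On a small disc $D$ centred at $\zeta_0$, the sub-mean value inequality and Fatou's lemma give $0\le-\int_Du<0$, a contradiction.
\end{proof}

\begin{cor}\label{nofol}
Let $(s,t)$ be holomorphic coordinates on a bidisc $B$ that meets $J^+$. Then $G^+$ cannot be harmonic on every disc $\{t={\rm const}\}$. In particular, $J^+\cap B$ is not a union of such discs.
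\end{cor}

\begin{proof}
Suppose that $G^+_{s\bar s}=0$. Positivity of $dd^cG^+$ gives $G^+_{s\bar t}=0$, so $G^+_s$ is holomorphic. It vanishes on $K^+\cap B$, because a non-negative harmonic function with a zero is identically zero. By (a), $G^+_s\equiv0$, and $\xi=\pa_s$ contradicts Proposition \ref{nofield}. Finally, if $J^+\cap B$ were a union of the discs, each disc would lie in $K^+$ or in $U^+$, and $G^+$ would be harmonic on it.
\end{proof}

Thus $J^+$ is nowhere subordinate to a local holomorphic foliation. This answers Question 31 of \cite{Q}, for which partial answers were given in \cite{CD2}.

\section{Proof of Theorem 1.1}

\noindent First, $\Jac F\not\equiv0$. Otherwise, since $F$ is not constant, (a) provides coordinates $(s,t)$ near a point of $J_f^+$ in which $F$ depends only on $t$, contrary to Corollary \ref{nofol}. By (a) and the identity theorem, we may therefore shrink $\Om$ and assume that $F$ is injective. The hypothesis is now symmetric in $F$ and $F^{-1}$. Write $d=d_f$ and
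\[
u=G_f^+,\qquad v=G_g^+\circ F,\qquad S=u+v,\qquad Z=K_f^+\cap\Om .
\]
Both $u$ and $v$ vanish exactly on $Z$ and are pluriharmonic on $\Om\setminus Z$.

\step{$F$ preserves the foliations:}

\noindent Define $\Theta$ on $\Om\setminus Z$ by $\pa u\wedge\pa v=\Theta\,dx\wedge dy$. We show that $\Theta\equiv0$.

\begin{lem}\label{theta}
$\Theta$ extends holomorphically to $\Om$.
\end{lem}

\begin{proof}
Set $\Theta=0$ on $Z$. Continuous plurisubharmonic functions have gradients in $L^2_{\rm loc}$, so $\Theta\in L^1_{\rm loc}$. Let $\Lambda$ be smooth and non-decreasing, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. For $t>0$ put
\[
\alpha_t=\Lambda'(S/t)\,dS\wedge d^cS=dd^c\Big(t\int_0^S\Lambda(\tau/t)\,d\tau\Big).
\]
This is a smooth closed positive form. Its potential lies between $0$ and $tS$, so its mass on each compact set is $O(t)$. On its support, $v$ is pluriharmonic and $v\le2t$. For a cut-off function $\chi\ge0$ we get
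\[
\int\chi\,\alpha_t\wedge dv\wedge d^cv=\frac12\int v^2\,dd^c\chi\wedge\alpha_t=O(t^3).
\]
The left side is a constant multiple of $\int\chi\,\Lambda'(S/t)|\Theta|^2$. By the Cauchy--Schwarz inequality,
\[
\bar\pa\big(\Lambda(S/t)\Theta\big)=t^{-1}\Lambda'(S/t)\,\Theta\,\bar\pa S
\]
has $L^1$ norm $O(t^{-1}t^{3/2}t^{1/2})=O(t)$ on compact sets. Letting $t\to0$ gives $\bar\pa\Theta=0$ in the sense of distributions.
\end{proof}

Next we recall the monotonicity formula of Alt--Caffarelli--Friedman \cite{ACF}. Let $w$ be continuous on a disc $D(s_0,r)\subset\C$ and harmonic where it is non-zero, with $w(s_0)=0$. Then
\[
\rho^{-4}\int_{D(s_0,\rho)}|\nabla w^+|^2\int_{D(s_0,\rho)}|\nabla w^-|^2
\]
is non-decreasing in $\rho$. If $w$ is smooth near $s_0$, letting $\rho\to0$ and using Caccioppoli's inequality at $\rho=r/2$ gives
\begin{equation}\label{acf}
|\nabla w(s_0)|\le Cr^{-1}\sup|w|.
\end{equation}

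Let $p$ be a saddle point of $f$. By (a) and (c), it suffices to prove that $\Theta(z_0)=0$ for each $z_0\in W^s(p)\cap\Om$. For this we may replace $f$ by an iterate that fixes $p$, and $F$ by $F\circ f^{-k}$, so that $z_0$ lies on $W^s_{\rm loc}(p)$ close to $p$. Let $\lambda$ be the unstable multiplier. By \cite[Lemma 4.2]{DF}, there are coordinates $(s,t)$ near $p$ with $W^s_{\rm loc}=\{s=0\}$ and $W^u_{\rm loc}=\{t=0\}$, in which
\[
f^n(\lambda^{-n}\zeta,t)\to(\zeta,0)
\]
uniformly for small $(\zeta,t)$. Write $z_0=(0,t_0)$.

The function $G_f^+(\zeta,0)$ vanishes at $0$ but not identically near $0$, since $W^u(p)$ is unbounded. Choose a closed disc $E$ on which it is positive and has no critical point, and a small disc $E'$ centred at $t_0$. On $E\times E'$ put
\[
u_n(\zeta,t)=d^nu(\lambda^{-n}\zeta,t),\qquad v_n(\zeta,t)=d^nv(\lambda^{-n}\zeta,t).
\]
Then $u_n\to G_f^+(\zeta,0)$, so $u_n$ and $v_n$ are pluriharmonic for large $n$.

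Applying \eqref{acf} to $w=u(s_0,t)v(\cdot,t)-v(s_0,t)u(\cdot,t)$ gives $|u\,\pa_sv-v\,\pa_su|\le CS$ near $z_0$, off $Z$. Let $\ep_n$ be the supremum of $S(\lambda^{-n}\zeta,t)$ on $E\times E'$, so that $\ep_n\to0$, and let $\eta_n=d^{2n}|\lambda|^{-n}\ep_n$. Then
\[
\left|\frac{\pa_\zeta v_n}{\pa_\zeta u_n}-\frac{v_n}{u_n}\right|\le C\eta_n .
\]
The first quotient is holomorphic and the second is real. So on a smaller bidisc both equal $c_n+O(\eta_n)$, for a real constant $c_n$. The pluriharmonic function $v_n-c_nu_n$ is then $O(\eta_n)$ there, and so is its gradient at the centre $(\zeta_0,t_0)$. Therefore $\pa u_n\wedge\pa v_n=O(\eta_n)$ at this point, which means that $\Theta(\lambda^{-n}\zeta_0,t_0)=O(\ep_n)$. Hence $\Theta(z_0)=0$.

We have shown that, on $\Om\setminus Z$ and on its image respectively,
\begin{equation}\label{fol}
\omega_g(DF\,\X_f)=0,\qquad \omega_f(D(F^{-1})\,\X_g)=0 .
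\end{equation}
By \eqref{equiv}, the same identities hold for every map $g^m\circ F\circ f^{-n}$.

\step{The Jacobian of $F$ is constant:}

\noindent Suppose not. By (a), some bidisc $B\Subset\Om$ meeting $J_f^+$ has coordinates $(s,t)$ in which $t$ is a branch of $\log\Jac F$.

\medskip\noindent{\it Choice of a point.} Let $B_n$ be the set of $z\in B$ such that $|dt(e)|^2\le n\Vert Df^n(z)e\Vert^2$ for all tangent vectors $e$ at $z$. Let $\beta=i\,dx\wedge d\bar x+i\,dy\wedge d\bar y$. The sets $f^n(B\cap K^+_f)$ are uniformly bounded, so
\[
\int_{B_n}\mu_f^+\wedge i\,dt\wedge d\bar t\le n\int_B\mu_f^+\wedge(f^n)^*\beta=nd^{-n}\int_{f^n(B)}\mu_f^+\wedge\beta=O(nd^{-n}).
\]
Up to a constant, $\mu_f^+\wedge i\,dt\wedge d\bar t$ is the integral over $t$ of the measures $\Delta u(\cdot,t)$, and it is non-zero by Corollary \ref{nofol}. By the Borel--Cantelli lemma, there is a slice $\{t=t_0\}$ on which $\Delta u\ne0$ and $\Delta u$-almost every point lies in only finitely many $B_n$. We now regard $u,v,S$ as functions of $s$ on this slice.

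The functions $h_k=\max(0,S-ku,S-kv)$ are subharmonic and decrease to $0$ locally uniformly. So the mass of $\Delta h_k$ on each compact set tends to $0$. By the differentiation theorem and the weak maximal inequality for Radon measures \cite[Chapter 2]{Ma}, $\Delta S$-almost every $s_0$ has the following properties, where $D_r=D(s_0,r)$:
\begin{itemize}
\item[(i)] $\Delta S(D_r)\ge cr^2$ for some $c>0$ and all small $r$;
\item[(ii)] for each $\ep>0$ there is $k$ with $\Delta h_k(D_r)\le\ep\,\Delta S(D_r)$ for all small $r$.
\end{itemize}
Since $\Delta u\le\Delta S$, we can fix such an $s_0$ for which $z_0=(s_0,t_0)$ lies in $Z$ and in only finitely many $B_n$.

\medskip\noindent{\it Choice of scales.} Let $r_j=2^{-j}r_0$ with $r_0$ small, and $\ep_j=\sup_{D_{r_j}}S$. Then $\ep_j\to0$, and $\ep_j\ge C^{-1}4^{-j}$ by (i) and Jensen's formula. Let $n_j,m_j$ be the largest integers with $d_f^{n_j}\ep_j\le1$ and $d_g^{m_j}\ep_j\le1$. They are non-decreasing, unbounded and $O(j)$. For $\zeta\in\D$ put
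\[
F_j=g^{m_j}\circ F\circ f^{-n_j},\qquad \gamma_j(\zeta)=f^{n_j}(s_0+r_j\zeta,t_0),\qquad \tilde\gamma_j=F_j\circ\gamma_j .
\]
By \eqref{growth}, the discs $\gamma_j$ and $\tilde\gamma_j$, together with all the intermediate iterates, lie in a fixed bounded set. Define
\[
\tau_j=\big(1+\Vert DF_j\Vert^2+\Vert(DF_j)^{-1}\Vert^2+\Vert D^2F_j\Vert\big)\circ\gamma_j .
\]
Let $T_j$ and $T_j'$ be the suprema of $\tau_j$ on $\{|\zeta|<1\}$ and $\{|\zeta|<1/2\}$. Within a bounded set, composing with $f^{-1}$ on the right or with $g$ on the left multiplies this expression by at most a constant. Hence
\[
T_{j+1}\le C^{(n_{j+1}-n_j)+(m_{j+1}-m_j)}\,T_j' .
\]
Since $T_k\ge1$, it follows that
\[
\prod_{j<k}\frac{T_j}{T_j'}\cdot\frac{\ep_j}{\ep_{j+1}}\le C^k\qquad(k\ge1).
\]
All these ratios are at least $1$. So we can pass to a subsequence of indices $j$ along which $T_j\le CT_j'$ and $\ep_j\le C\ep_{j+1}$.

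We may also assume that $\gamma_j\to\gamma$ and $\tilde\gamma_j\to\tilde\gamma$, and that $u(s_0+r_j\zeta)/\ep_j$ and $v(s_0+r_j\zeta)/\ep_j$ converge locally uniformly. Their limits $u_\infty$ and $v_\infty$ are positive multiples of $G_f^+\circ\gamma$ and $G_g^+\circ\tilde\gamma$. The sum $S_\infty=u_\infty+v_\infty$ vanishes at $0$, and it is not identically zero because $\ep_j\le C\ep_{j+1}$.

By (ii) and Jensen's formula, for each $\ep>0$ there is $k$ such that
\[
\max(0,S_\infty-ku_\infty,S_\infty-kv_\infty)
\]
has mean at most $\ep$ on every circle $|\zeta|=\rho<1$. This function is at least $S_\infty$ on $\{u_\infty v_\infty=0\}$, so $S_\infty=0$ almost everywhere on that set. Hence $D=\{u_\infty>0,\ v_\infty>0\}$ is non-empty, and is dense in both $\{u_\infty>0\}$ and $\{v_\infty>0\}$. Neither function is constant on a component of its positivity set. So, on a dense subset of $D$, the pairs $(\gamma',\X_f(\gamma))$ and $(\tilde\gamma',\X_g(\tilde\gamma))$ are bases of $\C^2$.

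\medskip\noindent{\it Claim:} $T_j$ is bounded along this subsequence.

\medskip\noindent If not, we may assume that $T_j\to\infty$ and that the holomorphic limits
\[
M=\lim\frac{DF_j(\gamma_j)}{\sqrt{T_j}},\qquad \tilde M=\lim\frac{DF_j(\gamma_j)^{-1}}{\sqrt{T_j}},\qquad M_2=\lim\frac{D^2F_j(\gamma_j)}{T_j}
\]
exist on $\D$. They are not all zero, since $T_j\le CT_j'$.

We have $M\gamma'=\lim\tilde\gamma_j'/\sqrt{T_j}=0$, and $\omega_g(M\X_f)=0$ on $D$ by \eqref{fol}. Thus $\omega_g\circ M=0$ on $D$, and so on $\{v_\infty>0\}$. Proposition \ref{nofield}, applied to $g$, $\tilde\gamma$ and the columns of $M$, gives $M=0$. By symmetry, $\tilde M=0$.

Differentiating $DF_j(\gamma_j)$ in $\zeta$ shows that $M_2(\gamma',\cdot)=0$. Differentiating the identity $\omega_g(DF_j\X_f)=0$ along $\X_f$ shows that, at each point of $D$,
\[
\omega_g\big(D^2F_j(\X_f,\X_f)\big)=O(1+\Vert DF_j\Vert^2)=o(T_j),
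\]
where the last equality uses $M=0$. So $\omega_g\circ M_2=0$ on $D$, and Proposition \ref{nofield} gives $M_2=0$. This contradiction proves the claim.

\medskip

By the claim, the differential of $\log\Jac F_j$ is bounded at $f^{n_j}(z_0)$. But $\log\Jac F_j$ differs from $t\circ f^{-n_j}$ by a constant. So $|dt(e)|\le C\Vert Df^{n_j}(z_0)e\Vert$ for all $e$, and $z_0\in B_{n_j}$ for infinitely many $j$. This contradicts the choice of $z_0$. Hence $\Jac F$ is constant.

\medskip

By \eqref{fol}, $F^*\omega_g=h\,\omega_f$ for a holomorphic function $h$ without zeros on $\Om\setminus Z$. Both forms are closed, so $h$ is constant along the orbits of $\X_f$. Therefore
\begin{equation}\label{kappa}
DF\,\X_f=\kappa\,\X_g\circ F,
\end{equation}
where $\kappa=\Jac F/h$ is also constant along these orbits.

\step{The renormalizations of $F$ are almost polynomial:}

\noindent We now reset the notation $z_0$, $m_n$, $F_n$. Fix any $z_0\in J_f^+\cap\Om$. Let $\theta=\log d_f/\log d_g$ and $m_n=\lfloor n\theta\rfloor+m_0$, so that $d_g^{m_n}$ is comparable to $d^n$.

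\begin{prop}\label{approx}
There are $m_0,N\in\mathbb N$, $c>0$ and a ball $\Om'\subset\Om$ centred at $z_0$ with the following property. For large $n$, there are a holomorphic map $F_n$ on $B(0,e^{cd^n})$ and a polynomial map $P_n$ of degree at most $N$ such that
\[
F_n\circ f^n=g^{m_n}\circ F\ \text{ on }\Om',\qquad \Vert F_n-P_n\Vert\le e^{-d^n}\ \text{ on }B(0,e^{cd^n}).
\]
The coefficients of the $P_n$ are bounded.
\end{prop}

\begin{proof}
Let $\gamma$ be a holomorphic map from a neighbourhood of $\overline\D$ to $\Om$, with $\gamma(0)=z_0$ and $u\circ\gamma\not\equiv0$. Choose a compact set $L\subset\pa\D$ on which $u\circ\gamma>0$, large enough that
\begin{equation}\label{L}
4c:=\int_Lu\circ\gamma-2d\int_{\pa\D\setminus L}u\circ\gamma>0,
\end{equation}
where arc length is normalized to have mass one. Then choose $m_0$ so that $d_g^{m_n}v\ge2d^nu$ on $\gamma(L)$ for all $n$. Put $F_n=g^{m_n}\circ F\circ f^{-n}$ on $f^n(\Om)$.

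We claim that there is $C_1$ such that, for $z=\gamma(\zeta)$ with $|\zeta|=1$ and $n$ large, the germ of $F_n$ at $f^n(z)$ extends to a ball of radius $2\rho_n(\zeta)$, on which $\Vert F_n\Vert\le e^{C_1d^n}$. Here
\begin{equation}\label{radius}
\log\rho_n(\zeta)=\begin{cases}d^nu(z)-Cn,&\zeta\in L,\\ -2d^{n+1}u(z)-Cn,&\zeta\notin L.\end{cases}
\end{equation}

Consider first $\zeta\notin L$. By \eqref{growth}, $f^{-1}$ has Lipschitz constant at most $Ce^{d^{k+1}u(z)}$ on $B(f^k(z),1)$. So $f^{-n}$ maps a ball of the stated radius into a fixed compact subset of $\Om$. The bound on $F_n$ follows from \eqref{growth} for $g$.

Now let $\zeta\in L$ and $f^n(z)=(x_n,y_n)$. Choose a small holomorphic disc $\sigma$ in $\Om\setminus Z$ with $\sigma(0)=z$ and $\sigma^*\omega_f=ds$. By compactness, these discs and all the estimates below can be taken uniform in $\zeta\in L$. The map $s\mapsto f^n(\sigma(s/d^n))$ also pulls $\omega_f$ back to $ds$, so it equals $y_n\big((0,e^s)+o(1)\big)$. Put
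\[
\Psi_n(s,t)=\Phi^f_{y_n^2t}\big(f^n(\sigma(s/d^n))\big).
\]
By \eqref{asym}, $\Psi_n/y_n\to(te^{-s},e^s)$ near the origin. Hence $\Psi_n$ has a holomorphic inverse on $B(f^n(z),C^{-1}|y_n|)$, with values in $\D^2$, which sends $f^n(z)$ to the origin. By \eqref{equiv} and \eqref{kappa}, near the origin
\begin{equation}\label{ext}
F_n(\Psi_n(s,t))=\Phi^g_{a_n(s)t}\big(g^{m_n}(F(\sigma(s/d^n)))\big),
\end{equation}
where
\[
a_n(s)=y_n^2\,(d_f/\delta_f)^n(\delta_g/d_g)^{m_n}\,\kappa(\sigma(s/d^n)).
\]
For $|s|<1$ we have $|a_n(s)|\le C^ne^{2d^nu(z)}$. By \eqref{cone}, the initial point of the flow in \eqref{ext} has second coordinate of modulus comparable to $\exp(d_g^{m_n}v(z))\ge e^{2d^nu(z)}$, and its first coordinate is negligible in comparison. So, by \eqref{flow}, the right side of \eqref{ext} is holomorphic on all of $\D^2$ and bounded by $e^{C_1d^n}$. This proves the claim.

For each multi-index $\alpha$, the function $\log\Vert(\pa^\alpha F_n)(f^n(\gamma(\zeta)))/\alpha!\Vert$ is subharmonic near $\overline\D$. On $\pa\D$ it is at most $C_1d^n-|\alpha|\log\rho_n$, by the Cauchy estimates. By \eqref{L} and \eqref{radius}, the mean of $\log\rho_n$ is at least $3cd^n$ for large $n$. Therefore
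\[
\Vert(\pa^\alpha F_n)(f^n(z_0))/\alpha!\Vert\le e^{(C_1-3c|\alpha|)d^n}.
\]
The points $f^n(z_0)$ are bounded. So the Taylor series of $F_n$ at $f^n(z_0)$ converges on $B(0,e^{cd^n})$, and its terms there are bounded by $e^{(C_1-c|\alpha|)d^n}$. From now on $F_n$ denotes the sum of this series. Take $N\ge(C_1+2)/c$ and let $P_n$ be the Taylor polynomial of degree $N$. Choose $\Om'\Subset\Om$ so small that $u<c/2$ on it. Then $f^n(\Om')\subset B(0,e^{cd^n})$ for large $n$, and $F_n\circ f^n=g^{m_n}\circ F$ on $\Om'$ by the identity theorem.

It remains to bound $P_n$. By (c), there are finitely many saddle points whose values determine a polynomial of degree at most $N$. Let $q$ be one of them. The stable manifold of each point in its cycle meets $\Om'$, so there are $z_n\in\Om'\cap Z$ with $f^n(z_n)\to q$. The values $F_n(f^n(z_n))=g^{m_n}(F(z_n))$ are bounded by \eqref{growth}. Hence the coefficients of $P_n$ are bounded.
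\end{proof}

\step{$F$ is a polynomial automorphism:}

\noindent As in Levin's work \cite{Lv}, an accumulation of symmetries produces an infinitesimal one.

\begin{lem}\label{isolated}
Let $\sigma_n$ be holomorphic maps on balls exhausting $\C^2$, with $\sigma_n\to\id$ locally uniformly, and let $0\le\eta_n\to0$. Suppose that there is $N'$ such that, for each $k\ge0$, there are polynomial maps $R_{n,k}$ of degree at most $N'$ with
\[
f^k\circ\sigma_n\circ f^{-k}=R_{n,k}+O(\eta_n)
\]
on each compact set. Then $\sigma_n=\id+O(\eta_n)$ on each compact set.
\end{lem}

\begin{proof}
Let $\ep_n\to0$ be the norm of the coefficients of $R_{n,0}-\id$. If the conclusion fails, then along a subsequence $\ep_n>0$, $\eta_n/\ep_n\to0$, and $(\sigma_n-\id)/\ep_n$ tends to a polynomial vector field $\xi\ne0$. Then $(f^k\circ\sigma_n\circ f^{-k}-\id)/\ep_n\to f^k_*\xi$, so $\deg f^k_*\xi\le N'$ for all $k\ge0$. These fields span a finite-dimensional $f_*$-invariant space, which contains an eigenvector. But by Brunella's theorem \cite{Br}, a H\'enon map preserves no algebraic foliation.
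\end{proof}

Let $\mathcal L$ be the set of limits of subsequences of $(F_n)$. It is a non-empty compact set of polynomial maps of degree at most $N$. Proposition \ref{approx} applied to $F^{-1}$ gives maps $\hat F_m$ for which $\hat F_{m_n}\circ F_n=f^{k_n}$, with $k_n$ bounded. This identity holds near $f^n(z_0)$, and hence on any given ball for large $n$. Passing to the limit, each $P\in\mathcal L$ has a polynomial left inverse and is therefore an automorphism. Recall that a polynomial automorphism of $\C^2$ has the same degree as its inverse.

For $k\ge0$ write $A^{[k]}=g^{\lfloor k\theta\rfloor}\circ A\circ f^{-k}$. The identity theorem also shows that, on any given ball and for large $n$, the map $F_n^{[k]}$ equals $F_{n+k}$ or $g^{-1}\circ F_{n+k}$. Hence $F_n^{[k]}$ is within $O(e^{-d^n})$ of a polynomial map of degree at most $Nd_g$, and
\[
P^{[k]}\in\mathcal L\cup g^{-1}\mathcal L\qquad\text{for }P\in\mathcal L.
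\]
We apply Lemma \ref{isolated} twice, with $N'=(Nd_g)^2$, using the identity
\[
f^k\circ(P^{-1}\circ A)\circ f^{-k}=(P^{[k]})^{-1}\circ A^{[k]}.
\]

First let $A$ run through a sequence in $\mathcal L$ tending to $P$, and take $\eta_n=0$. The lemma shows that $P$ is isolated, so $\mathcal L$ is finite. Fix $P\in\mathcal L$. Then $P^{[k]}$ takes the same value for infinitely many $k$, which gives
\[
P\circ f^a=g^b\circ P
\]
for some $a,b\ge1$. Comparing the growth of degrees, $b=a\theta$. So the sequence $Q_n=g^{-m_n}\circ P\circ f^n$ has period $a$. Choose a subsequence along which $F_n\to P$ and $Q_n$ equals a fixed map $Q$. Then $Q\circ f^a=g^b\circ Q$, and in particular $Q(K_f^+)=K_g^+$.

Second, take $A=F_n$ along this subsequence. The lemma gives $F_n-P=O(e^{-d^n})$ on compact sets. For $z\in\Om'\cap Z$, it follows that
\[
g^{m_n}(F(z))-g^{m_n}(Q(z))=(F_n-P)(f^n(z))=O(e^{-d^n}).
\]
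The forward orbits of $F(z)$ and $Q(z)$ lie in a ball on which $g^{-1}$ is Lipschitz. Thus $\Vert F(z)-Q(z)\Vert\le C^ne^{-d^n}\to0$. So $F=Q$ on $\Om'\cap Z$, and by (a) on all of $\Om$. This completes the proof of Theorem \ref{local}.

\section{Proof of Theorem 1.2}

\noindent The measure $\mu_f$ is ergodic, has exponents $\chi>0>\chi^-$, and has non-atomic conditional measures on stable manifolds \cite{BS3, BLS}. Let $E^s_f\oplus E^u_f$ be its Oseledets splitting. We need the following theorem of Cantat--Dujardin \cite[Theorem C and its corollary in \S2]{CD2}: {\it if $\Gamma$ is a holomorphic disc on which $G_f^+$ is not harmonic, then the support of $dd^c(G_f^+|_\Gamma)$ is not a $C^1$ curve.}

We begin with a rescaling lemma, which is a variant of the renormalization used in \cite{DF}.

\begin{lem}\label{blowup}
For $\mu_f$-almost every $z$ there is a set $\mathcal J\subset\mathbb N$, whose complement has upper density less than $1/4$, with the following property. Every sequence $j\to\infty$ in $\mathcal J$ has a subsequence along which, for suitable $c_j>0$,
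\[
c_j\,G_f^+(z+2^{-j}w)\to a(\ell(w))
\]
locally uniformly on $\C^2$. Here $\ell$ is a linear form with kernel $E_f^s(z)$, and $a=G_f^+\circ\psi$ for an entire curve $\psi$. The function $a$ has polynomial growth, $a(0)=0$ and $a\not\equiv0$.
\end{lem}

\begin{proof}
Fix a small $\ep>0$. The Oseledets--Pesin reduction theorem \cite[Supplement]{KH} provides measurable Hermitian norms $|\cdot|_z$ and a function $L$ with
\[
\Vert\cdot\Vert\le|\cdot|_z\le L(z)\Vert\cdot\Vert,\qquad e^{-\ep}\le L(f(z))/L(z)\le e^\ep .
\]
In these norms the splitting is orthogonal, $Df$ contracts $E^s_f$, and it expands $E^u_f(z)$ by a factor $\lambda(z)\in[e^{\chi-\ep},e^{\chi+\ep}]$. Write $z_k=f^k(z)$, $|\cdot|_k=|\cdot|_{z_k}$ and $\Lambda_n=\prod_{k<n}\lambda(z_k)$.

Let $n(j)$ be the largest $n$ with $\Lambda_n\le2^j$. Then $\Lambda_{n(j)}$ is comparable to $2^j$, we have $n(j)\le Cj$, and each $n$ comes from at most $C$ values of $j$. By the ergodic theorem, $\mathcal J=\{j:L(z_{n(j)})\le L_0\}$ has the required density if $L_0$ is large. It remains to study
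\[
\Psi_n(w)=f^n(z+w/\Lambda_n)
\]
for those $n$ with $L(z_n)\le L_0$. For such $n$ and $k\le n$,
\[
L(z_k)\le L_0e^{\ep(n-k)},\qquad \Lambda_k/\Lambda_n\le e^{-(\chi-\ep)(n-k)}.
\]

Put $w_k=f^k(z+w/\Lambda_n)-z_k$. As long as $|w_k|_k\le1$, the norm of $Df$ from $|\cdot|_k$ to $|\cdot|_{k+1}$ along the segment $[z_k,z_k+w_k]$ is at most
\begin{equation}\label{distort}
\lambda(z_k)\big(1+CL(z_{k+1})|w_k|_k\big).
\end{equation}
Suppose that $|w|_0\le c\,e^{(\chi-2\ep)i}$, where $0\le i\le n$ and $c>0$ is a small constant. By induction on $k$,
\[
|w_k|_k\le2|w|_0\Lambda_k/\Lambda_n\le1\qquad(k\le n-i).
\]
Indeed, under this bound the terms $CL(z_{k+1})|w_k|_k$ with $k<n-i$ are dominated by a geometric series with sum $O(c)$. So the product of the second factors in \eqref{distort} is at most $2$.

Thus $\Psi_n(w)$ is the image under $f^i$ of a point in a fixed bounded set. It follows that these $\Psi_n$ form a normal family on $\C^2$, and that $G_f^+\circ\Psi$ has polynomial growth for every limit $\Psi$.

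If $e\in E_f^u(z)$, then $\Vert D\Psi(0)e\Vert\ge|e|_0/L_0$, so $\Psi$ is not constant. If $e\in E_f^s(z)$ and $|w|_0\le c$, then for each fixed $k$, \eqref{distort} gives
\[
\Vert D\Psi_n(w)e\Vert\le2\,|Df^k(z+w/\Lambda_n)e|_k/\Lambda_k .
\]
Letting $n\to\infty$ and then $k\to\infty$, we get $D\Psi(w)e=0$. Hence $\Psi=\psi\circ\ell$ with $\ker\ell=E_f^s(z)$.

Finally, $\psi(0)\in K_f$, and $\psi(\C)\subset K_f^-$ because $G_f^-\circ\Psi_n\to0$. Since $\psi$ is unbounded, $G_f^+\circ\psi\not\equiv0$. The lemma follows from the identity $G_f^+\circ\Psi_n(w)=d_f^nG_f^+(z+w/\Lambda_n)$, after passing to a subsequence along which $2^{-j}\Lambda_{n(j)}$ converges.
\end{proof}

For $a$ as in the lemma, the support of $\Delta a$ is $\pa\{a>0\}$. It is non-empty and, since $a$ is continuous, it has no isolated points.

\step{Hypothesis {\rm(i)} implies hypothesis {\rm(ii)}:}

\noindent This comparison goes back to Levenberg \cite{Le}; see also \cite{Du}. The set $K_f$ is the polynomial hull of $J_f^*$, and $G_f=\max(G_f^+,G_f^-)$ satisfies $(dd^cG_f)^2=\mu_f$ \cite{BS1, BS3}. So $F(K_f)=K_g$ in all three cases of (i). As $G_f$ is maximal off $K_f$, we have $G_g\circ F\le CG_f$ on a large ball. On this ball the functions $\max(CG_f,\,G_g\circ F+\ep)$ tend uniformly to $CG_f$ as $\ep\to0$, and their Monge--Amp\`ere measures equal $F^*\mu_g$ near $K_f$. Hence $F^*\mu_g\le C^2\mu_f$.

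\step{$F$ preserves the Oseledets splittings:}

\noindent By (ii), $\mu_f$ and $F^*\mu_g$ are equivalent on some set $Y$ of positive measure. For almost every $z\in Y$, Lemma \ref{blowup} applies to $f^{\pm1}$ at $z$ and to $g^{\pm1}$ at $F(z)$. Moreover, by the differentiation theorem there is $h(z)>0$ with
\begin{equation}\label{density}
|F^*\mu_g-h(z)\mu_f|\big(B(z,r)\big)=o\big(\mu_f(B(z,r))\big)\qquad(r\to0).
\end{equation}
The four sets $\mathcal J$ have infinite intersection. Choose a sequence in it along which all four rescalings converge.

Pull the measures back by $w\mapsto z+2^{-j}w$. Wedge products are continuous under locally uniform convergence of potentials. So suitable multiples of the pull-backs of $\mu_f$ converge to a non-zero product measure. Its support is a product $\mathcal A\times\mathcal B$ in linear coordinates whose axes are $E^u_f(z)$ and $E^s_f(z)$. Here $\mathcal A=\pa\{a>0\}$ for a function $a$ as in Lemma \ref{blowup}, and $\mathcal B$ arises in the same way from $f^{-1}$.

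Likewise, suitable multiples of the pull-backs of $F^*\mu_g$ converge to a non-zero measure whose support is a product with respect to the axes
\[
DF(z)^{-1}E^u_g(F(z))\quad\text{and}\quad DF(z)^{-1}E^s_g(F(z)).
\]
By \eqref{density} the two limits are proportional, so they have the same support. Let $\Pi$ be the projection onto one of the latter axes along the other. Then
\[
w+\Pi(w'-w)\in\mathcal A\times\mathcal B\qquad\text{for all }w,w'\in\mathcal A\times\mathcal B .
\]

Suppose that $\Pi$ is not diagonal in the first coordinates. Exchanging $f$ and $f^{-1}$ if necessary, the first coordinate $c$ of $\Pi(0,1)$ is non-zero. Taking $w=(\alpha,\beta)$ and $w'=(\alpha,\beta')$ shows that $\mathcal A$ is invariant under translation by $c(\beta'-\beta)$, for all $\beta,\beta'\in\mathcal B$. Since $\mathcal B$ has no isolated points, the closed group of translations preserving $\mathcal A$ is not discrete, and so it contains a real line.

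Thus $\mathcal A$ is a union of parallel lines, and each component of $\{a>0\}$ is a strip or a half-plane. Strips are excluded by the Phragm\'en--Lindel\"of principle, because $a$ has polynomial growth. So $\mathcal A$ consists of one or two lines. The image under $\psi$ of a small disc, centred at a point of $\mathcal A$ where $\psi'\neq0$, now contradicts the theorem of Cantat--Dujardin.

Hence $\Pi$ is diagonal, that is, $DF(z)$ maps the pair of lines $\{E_f^s,E_f^u\}$ to $\{E_g^s,E_g^u\}$. The map $g^{-1}$ becomes a H\'enon map when $x$ and $y$ are interchanged. So, replacing $g$ by $g^{-1}$ if necessary, we may assume that
\begin{equation}\label{tangent}
DF\,E_f^s=E_g^s\circ F
\end{equation}
on a subset of $Y$ of positive measure.

\step{$F$ maps $K_f^+$ onto $K_g^+$:}

\noindent We use the tangency argument of \cite[Lemma 6.4]{BLS}, as in \cite[\S2]{Du}. Choose a compact set $Y'\subset Y$ of positive measure on which \eqref{tangent} holds and (c) applies to both maps. We may also assume that the local stable manifolds of $g$ at the points of $F(Y')$ have uniform size and vary continuously. Since the stable conditional measures are non-atomic, there are $z\in Y'$ and points $z_i\in Y'\setminus\{z\}$ that converge to $z$ within $W_f^s(z)$.

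In affine coordinates centred at $F(z)$, write
\[
F(W^s_{f,\rm loc}(z)),\qquad W^s_{g,\rm loc}(F(z)),\qquad W^s_{g,\rm loc}(F(z_i))
\]
as the graphs of functions $\varphi$, $\varphi_0$, $\varphi_i$ over a fixed small disc. By \eqref{tangent}, $\varphi-\varphi_i$ has a multiple zero at a point $x_i\ne0$, and $x_i\to0$.

Suppose that $\varphi-\varphi_0$ vanishes to finite order $k\ge1$ at $0$. For large $i$, the function $\varphi_i-\varphi_0$ is non-zero at $x_i$. It then has no zeros, because two local stable manifolds that meet coincide near the meeting point. It is also small, so Harnack's inequality for $-\log|\varphi_i-\varphi_0|$ gives
\[
\left|\frac{(\varphi-\varphi_0)'}{\varphi-\varphi_0}(x_i)\right|=\left|\frac{(\varphi_i-\varphi_0)'}{\varphi_i-\varphi_0}(x_i)\right|\le C\log\frac1{|(\varphi-\varphi_0)(x_i)|}\le C\log\frac1{|x_i|}.
\]
This is impossible, since the left side is asymptotic to $k/|x_i|$.

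So $\varphi=\varphi_0$, and $F(W_f^s(z))=W_g^s(F(z))$ by (d). Taking closures, $F(J_f^+)=J_g^+$ by (c). Applying (b) to $G_g^+\circ F$ and to $G_f^+\circ F^{-1}$ gives $F(K_f^+)=K_g^+$. Theorem \ref{local} now completes the proof of Theorem \ref{compact}.

\section{A remark on \textit{Short} $\C^2$'s}

\noindent A continuum of inequivalent \textit{Short} $\C^2$'s was constructed in \cite{BPV} from special hyperbolic maps, and the automorphisms of a single domain $\{G_f^+<c\}$ were determined in \cite{BV}. Theorem \ref{local} applies to any pair of these domains.

\begin{thm}
Let $f,g$ be H\'enon maps and $c,c'>0$. Every biholomorphism
\[
F:\{G_f^+<c\}\to\{G_g^+<c'\}
\]
is the restriction of a polynomial automorphism that conjugates a positive iterate of $f$ to a positive iterate of $g$.
\end{thm}

\begin{proof}
Let $p$ be a saddle point of $f$. The bounded plurisubharmonic function $v=G_g^+\circ F$ is constant on $W^s(p)\cong\C$, and hence on $J_f^+$.

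Suppose that this constant is positive. Since $\omega_g$ has no zeros, there are coordinates $(s,t)$ on a bidisc $B$ meeting $J_f^+$ in which $v=\operatorname{Re}t$. Then $t$ is locally constant along $W^s(p)$. By (d), $W^s(p)\cap B$ is a union of discs $\{t=\text{const}\}$, and so is its closure $J_f^+\cap B$. This contradicts Corollary \ref{nofol}.

So $v=0$ on $J_f^+$, and $F(K_f^+)\subset K_g^+$ by (b). The same argument applies to $F^{-1}$, and the result follows from Theorem \ref{local}.
\end{proof}

\providecommand{\sm}{\setminus}
\end{document}
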